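\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\AAA}{\mathrm A}
\newcommand{\HHH}{\mathrm H}
\newcommand{\EEE}{\mathrm E}
\newcommand{\DD}{\mathsf D}
\newcommand{\VV}{\mathbf V}
\newcommand{\qol}{\mathfrak q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Smooth Geometric Evolutions Approximating Brakke Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

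\begin{abstract}
De~Giorgi proposed to continue the mean curvature flow past its singularities as the limit, for $\eps\to0$, of the smooth gradient flows of functionals like
$$
\int_M 1+\eps^{2m}|\nabla^m\nu|^2\,d\mu\,,\qquad 2m>n=\dim M\,.
$$
Convergence was known only before the first singular time. We add two controls to these flows: $\eps$ is halved whenever the bending term reaches a small threshold, which happens finitely many times, and the motion is slowed down near points where the curvature is much larger than $1/\eps$.

We prove that, in every dimension and codimension and for every closed initial immersion, the controlled flows exist forever and subconverge at all times to an integral Brakke flow. The area can be replaced by any smooth anisotropic energy satisfying the atomic condition. For the flows without controls we reach the same conclusion if $\eps$ times the curvature tends to zero in $L^{4m}$ of space--time. Whether this always happens is left open.
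\end{abstract}

\maketitle

\section{Introduction}

De~Giorgi's program~\cite{dg} for a singular geometric flow has two steps. One first adds to the energy a small term of high order whose gradient flow never becomes singular. One then lets the coefficient of this term go to zero and identifies the limit. For the area, Mantegazza~\cite{man} carried out the first step with the functionals
\begin{equation}\label{model}
\int_M 1+\eps^{2m}|\nabla^m\nu|^2\,d\mu\,,\qquad 2m>n\,,
\end{equation}
on closed immersed hypersurfaces of dimension $n$ with unit normal $\nu$. Eminenti and Mantegazza~\cite{em} did the same for the functionals originally suggested by De~Giorgi. Bellettini, Mantegazza and Novaga~\cite{bmn} proved that the latter flows converge to the mean curvature flow before its first singular time. They left open the real aim of the program, namely to obtain and characterize a limit flow for all times, in any dimension and codimension.

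After a singularity there are two difficulties. The topology cannot change, so a pinching neck leaves behind a tube of radius about $\eps$, and such thin parts might retain a definite amount of energy. Moreover, regions with curvature much larger than $1/\eps$ can carry a large stress on a small area, and might move energy over long distances with almost no dissipation. There is no maximum principle or monotonicity formula to exclude either event. We therefore study the equation
$$
w\,\frac{\partial\varphi}{\partial t}=-\text{($L^2$--gradient of~\eqref{model})}
$$
with two controls (Definition~\ref{controlled}).
\begin{itemize}
\item The parameter $\eps$ is halved each time the bending term in~\eqref{model} reaches a threshold $\delta$. This happens at most $C/\delta$ times in all, and $\delta$ may tend to zero as slowly as we wish.
\item The friction $w\geq1$ equals one except near points where the curvature exceeds a fixed, arbitrarily large multiple of $1/\eps$.
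\end{itemize}
Neither control modifies the immersion itself, so there is no surgery. As long as they are not triggered, the flow is exactly the one of~\cite{man}.

Our main result (Theorems~\ref{exist} and~\ref{main}) is the following.

\smallskip
{\em For every closed immersed submanifold of $\R^N$, of any dimension $n$ and any codimension, and for every $m>n/2$, controlled flows exist for all $t\geq0$. As $\eps,\delta\to0$, a subsequence converges at every time to an integral Brakke flow starting from the given submanifold.}
\smallskip

For embedded hypersurfaces whose level set flow does not fatten, the whole family converges to the level set flow (Corollary~\ref{levelset}). We do not prove unconditional convergence of the flows without controls. For them we reduce the problem to a single estimate: the same conclusion holds if $\eps\AAA\to0$ in $L^{4m}$ of space--time, where $\AAA$ is the second fundamental form (Theorem~\ref{pure}).

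De~Giorgi's program is not restricted to the area. We prove the main result for every smooth anisotropic energy satisfying the atomic condition of De~Philippis, De~Rosa and Ghiraldin~\cite{ddg}. For the area, Brakke flows were constructed by other methods in~\cite{brakke,ilm}. For the anisotropic motion of boundaries, see~\cite{adms} and the references therein. We know of no earlier existence theorem for integral anisotropic Brakke flows in higher codimension.

Lowering the parameter plays here the role that Struwe's monotonicity trick~\cite{struwe} has in Rivi\`ere's viscosity method for minimal surfaces~\cite{riv}. Curvature--weighted $L^2$ metrics go back to Michor and Mumford~\cite{mm}. We combine these two ideas with an elliptic estimate at the local scale of the immersion, which shows that the stress and the energy flux of the bending term vanish in the limit.

Integrality then requires a Michael--Simon inequality that tolerates a stress which is small only in $L^1$. Without the stress, the anisotropic inequality was recently proved by De~Philippis and Pigati~\cite{dp} and by Firester and Tsiamis~\cite{ft} for certain classes of integrands, and by De~Philippis, Gennaioli, Pigati and Rindler~\cite{dgpr} under the rank condition used here. We give a self--contained proof of the version we need. It uses the heat flow, in the spirit of~\cite{bct,stol}.

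\section{Notation and Preliminaries}

Throughout, $M$ is a closed connected manifold of dimension $n$, with $1\leq n<N$, and $m$ is an integer with $2m>n$. An immersion $\varphi:M\to\R^N$ induces a measure $\mu$, a connection $\nabla$ and a second fundamental form $\AAA$. Open geodesic balls are denoted by $B_s(p)$ and open Euclidean balls by $\BB_s(x)$. We identify a plane with the orthogonal projection onto it. The tangent plane is $P$, and $P^\perp=I-P$.

Let $\nu$ be the unit normal $(N-n)$--vector, defined locally up to sign and differentiated componentwise. As suggested in~\cite[Sec.~9]{man}, we set
$$
b=|\nabla^m\nu|^2\,,\qquad \cB(\varphi)=\int_M b\,d\mu\,.
$$
Since $|\nabla\nu|=|\AAA|$, Hamilton's interpolation inequality (\cite[Sec.~12]{ham}, \cite[Sec.~5]{man}), applied if necessary on the orientation cover, gives
\begin{equation}\label{hamilton}
\int_M|\AAA|^{2m}\,d\mu\leq C\,\cB(\varphi)\,,\qquad C=C(n,N,m)\,.
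\end{equation}

We write $\DD f$ for the gradient of a function on $M$, seen as a vector of $\R^N$, and we iterate $\DD$ componentwise. The symbol $\qol^k$ stands for any array of universal polynomials in the entries of $P,\DD P,\DD^2P,\dots$ whose monomials contain exactly $k$ derivatives. The symbol $*$ denotes a linear combination of products of components. Thus $\DD\qol^k=\qol^{k+1}$, and the tangential divergence formula reads $\int\DD f\,d\mu=\int f\,\qol^1\,d\mu$. Since $\nu\otimes\nu$ is a polynomial in $P$, we have $\DD\nu=\qol^1*\nu$. Hence $b=\qol^{2m}$, with at most $m$ derivatives on each factor.

For small $\theta>0$ we define the {\em flatness radius}
$$
r_\theta(p)=\sup\{s>0\,:\,|P_x-P_y|\leq\theta\ \text{ for all }x,y\in B_s(p)\}\,.
$$
It is positive, finite and $1$--Lipschitz. For $s\leq r_\theta(p)/2$, a neighborhood of $p$ lying between $B_s(p)$ and $B_{3s/2}(p)$ is a graph, with slope at most $2\theta$, over the disc of radius $s$ in $P_p$. A small constant $\eta=\eta(n,N,m)$ will be fixed in Lemma~\ref{elliptic}.

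Let $F$ be a smooth positive function on the Grassmannian of $n$--planes. For an $n$--varifold $\VV$, the first variation of $\int F\,d\VV$ along a vector field $Y$ is
$$
\delta_F\VV(Y)=\int\Sigma_F(P):DY\,d\VV\,,\qquad
\Sigma_F(P):\Xi=F(P)\,P:\Xi+dF(P)[P^\perp\Xi P+P\Xi^TP^\perp]\,.
$$
If $\delta_F\VV(Y)=-\int\HHH_F\cdot Y\,d\VV$ for a vector field $\HHH_F(x)$, we call $\HHH_F$ the $F$--mean curvature. For an immersion, $\HHH_F$ is normal and $|\HHH_F|\leq C|\AAA|$.

We always assume the {\em atomic condition}: for every probability measure on the Grassmannian, the average of $\Sigma_F$ has rank at least $n$, with equality only for Dirac masses. This holds for the area, where $F=1$ and $\Sigma_F(P)=P$. In codimension one it is equivalent to strict convexity~\cite{ddg}. We will use the following result.

\begin{teo}[\cite{ddg}]\label{rect}
If $\delta_F\VV$ is a Radon measure and the weight of $\VV$ has positive lower $n$--density almost everywhere, then $\VV$ is rectifiable.
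\end{teo}

\begin{dfn}
An {\em integral $F$--Brakke flow} is a family $(e_t)_{t\geq0}$ of Radon measures on $\R^N$ with the following properties. For almost every $t$, the measure $e_t$ is the projection on $\R^N$ of $F\VV_t$, for an integral varifold $\VV_t$ with $F$--mean curvature $\HHH_F$. Moreover, $\int_0^\infty\!\int|\HHH_F|^2\,d\VV_t\,dt<\infty$, and
\begin{equation}\label{brakke}
e_t(\phi)\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\Big(F\,\partial_t\phi-\phi|\HHH_F|^2+\HHH_F\cdot(FI-\Sigma_F)D\phi\Big)\,d\VV_t\,dt
\end{equation}
for all $0\leq t_1<t_2$ and all nonnegative $\phi\in C_c^\infty(\R^N\times[0,\infty))$.
\end{dfn}

For $F=1$ this is the usual notion of integral Brakke flow. Our approximating functionals are
$$
\cE_\eps(\varphi)=\int_M F(P)+\eps^{2m}|\nabla^m\nu|^2\,d\mu\,,\qquad 0<\eps\leq1\,.
$$

\section{First Variation}

Consider a smooth family of immersions with velocity $X$. Differentiating $\DD f=g^{ij}\partial_if\,\partial_j\varphi$ and the formulas for $P$ and $\mu$, we get
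$$
\partial_t\DD f=\DD\partial_tf+\qol^0*\DD X*\DD f\,,\qquad
\partial_tP=\qol^0*\DD X\,,\qquad \partial_t\,d\mu=\tr\DD X\,d\mu\,.
$$
By induction, $\partial_t\DD^iP=\sum_{j=1}^{i+1}\qol^{i+1-j}*\DD^jX$. Hence
$$
\partial_t(b\,d\mu)=\mathcal L(X)\,d\mu\,,\qquad\text{where}\quad
\mathcal L(X)=\sum_{j=1}^{m+1}\qol^{2m+1-j}*\DD^jX\,.
$$
Integration by parts gives
\begin{equation}\label{var1}
\frac{d}{dt}\cB=\int_M\mathcal L(X)\,d\mu=\int_M\qol^{2m}*\DD X\,d\mu=\int_M\EEE\cdot X\,d\mu\,,\qquad\EEE=\qol^{2m+1}\,.
\end{equation}
The field $\EEE$ is normal, because $\cB$ is invariant under reparametrization.

Now let $\phi$ be a smooth function on $\R^N$. Every term of $\phi\mathcal L(X)-\mathcal L(\phi X)$ contains a derivative of $\phi$. We move all the derivatives away from $X$ and use $\DD^i(\phi\circ\varphi)=\sum_{l=1}^i\qol^{i-l}*D^l\phi$. This gives
\begin{equation}\label{var2}
\frac{d}{dt}\int_M\phi\,b\,d\mu=\int_M\phi\,\EEE\cdot X\,d\mu+\sum_{l=1}^{m+1}\int_M X*\qol^{2m+1-l}*D^l\phi\,d\mu\,.
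\end{equation}

We also need the leading part of $\EEE$. On the graph of a function $u$, each $\qol^k$ with $k\geq1$ is a sum of terms
\begin{equation}\label{terms}
c(Du)*D^{j_1}u*\dots*D^{j_l}u\,,\qquad j_i\geq2\,,\quad\textstyle\sum_i(j_i-1)=k\,,
\end{equation}
with smooth coefficients $c$. The linear part of $\nu$ in $Du$ is an isometry, so the quadratic part of $b$ in $u$ is $|D^{m+1}u|^2$. Therefore the vertical component of $\EEE$, multiplied by the area element, is
\begin{equation}\label{graph}
2(-\Delta)^{m+1}u+R\,,
\end{equation}
where $R$ is a sum of terms~\eqref{terms} with $k=2m+1$, each having either $l\geq2$ or $c(0)=0$. Evaluating at a point where $Du=0$, we see that in arbitrary coordinates the part of $\EEE$ of order $2m+2$ is
\begin{equation}\label{symbol}
2(-1)^{m+1}\big(g^{i_0j_0}\cdots g^{i_mj_m}\,\partial_{i_0}\partial_{j_0}\cdots\partial_{i_m}\partial_{j_m}\varphi\big)^\perp\,.
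\end{equation}

The equation we study is
\begin{equation}\label{flow}
wX=\HHH_F-\eps^{2m}\EEE\,,\qquad X=\frac{\partial\varphi}{\partial t}\,,\qquad w\geq1\,.
\end{equation}
It is the gradient flow of $\cE_\eps$ for the metric $\int w|X|^2\,d\mu$. Let $\qol$ be the sum of the norms of $b$, of the array $\qol^{2m}$ in~\eqref{var1}, and of the arrays $\qol^{2m+1-l}$ in~\eqref{var2}. All of these have orders between $m$ and $2m$. We set
$$
\cD=\int_M w|X|^2\,d\mu\,,\qquad \cQ=\eps^{4m}\int_M\frac{\qol^2}{w}\,d\mu\,,\qquad
e_t=\varphi_\#\big((F+\eps^{2m}b)\mu\big)\,,
$$
and we let $\VV_t$ be the integral varifold induced by $\varphi(\cdot,t)$. The formulas above and the Cauchy--Schwarz inequality give the following.

\begin{prop}\label{balance}
A smooth solution of~\eqref{flow} satisfies $\frac{d}{dt}\cE_\eps=-\cD$. For every test field $Y$ on $\R^N$,
\begin{equation}\label{momentum}
\delta_F\VV_t(Y)=-\int_M wX\cdot Y\,d\mu+\int DY:dS_t\,,
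\end{equation}
where $S_t$ is a matrix--valued measure and
\begin{equation}\label{stress}
\|S_t\|+\eps^{2m}\cB\leq C\Big(\cQ\int_M w\,d\mu\Big)^{1/2}\,.
\end{equation}
For every test function $\phi(x,t)$,
\begin{equation}\label{local}
\frac{d}{dt}e_t(\phi)=e_t(\partial_t\phi)+\int_M\Big(-\phi w|X|^2+X\cdot(FI-\Sigma_F)D\phi\Big)\,d\mu+\mathcal R_\phi\,,
\qquad|\mathcal R_\phi|\leq C_\phi\sqrt{\cQ\cD}\,.
\end{equation}
\end{prop}

\section{Gradient Flow and Long Time Existence}

Fix a constant $K\geq4$, as large as we like. We call $w$ an {\em admissible friction} for $(\varphi,\eps)$ if $w=(\eps/\ell)^{2m}$ for a smooth function $\ell$ on $M$ such that
\begin{equation}\label{adm}
|\nabla\ell|\leq K\,,\qquad \min\{\eps,\tfrac K4\,r_{\eta/2}\}\leq\ell\leq\min\{\eps,K r_\eta\}\,.
\end{equation}
In particular, $w(p)=1$ whenever $|\AAA|\leq cK/\eps$ on $B_{4\eps/K}(p)$, where $c=c(\eta)>0$.

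\begin{dfn}\label{controlled}
Let $\eps,\delta\in(0,1]$ satisfy $\eps^{2m}\cB(\varphi_0)<\delta$. A {\em controlled flow} with parameters $(\eps,\delta)$ is a continuous family of immersions $\varphi:M\times[0,\infty)\to\R^N$ starting from $\varphi_0$, smooth on each closed interval of a locally finite partition of $[0,\infty)$, which solves~\eqref{flow} on these intervals with a parameter $\eps(t)$ and a friction $w$ such that:
\begin{enumerate}
\item $\eps(0)=\eps$, and $\eps(t)$ is constant except that it is halved whenever $\eps(t)^{2m}\cB(\varphi_t)$ reaches $\delta$;
\item $w(\cdot,t)$ is admissible for $(\varphi_t,\eps(t))$.
\end{enumerate}
\end{dfn}

We use the compactness theorem of Langer and Breuning~\cite{langer,breu}. It states that a sequence of immersions of $M$ with bounded volume and with $\AAA$ bounded in $L^a$, for some $a>n$, has a subsequence which converges in $C^1$ to an immersion, after translations and reparametrizations.

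\begin{prop}\label{step}
Given $\eps$ and $E_0$, there is $\tau>0$ with the following property. Every smooth immersion with $\cE_\eps\leq E_0$ is the initial datum of a smooth solution of~\eqref{flow} on $[0,\tau]$ with admissible friction. The same is true with $w\equiv1$ in place of an admissible friction.
\end{prop}

\begin{proof}
It is enough to find a common existence time for a subsequence of any given sequence $\varphi_j$ of such immersions. By~\eqref{hamilton} and the compactness theorem, we may assume that $\varphi_j\to\varphi_\infty$ in $C^1$.

{\em Choice of the friction.} Let $r^\infty$ be the radius $r_{3\eta/4}$ of $\varphi_\infty$, and let $\kappa>0$ be small. For all immersions close enough to $\varphi_\infty$ in $C^1$ we have
$$
(1-\kappa)\,r_{\eta/2}\leq r^\infty\leq(1+\kappa)\,r_\eta\,.
$$
Hence a suitable smoothing $\ell$ of $\min\{\eps,Kr^\infty/2\}$, equal to $\eps$ where $Kr^\infty\geq3\eps$, satisfies~\eqref{adm} for all of them. We fix $w=(\eps/\ell)^{2m}$, or $w=1$ for the last assertion.

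{\em Choice of the gauge.} Take a smooth bundle $\mathcal N$ of $(N-n)$--planes transversal to $\varphi_\infty$, and a smooth immersion $\psi$ very close to $\varphi_\infty$ in $C^1$. By the inverse function theorem, for large $j$ we can reparametrize $\varphi_j$ as $\psi+u_j$, where $u_j$ is a smooth section of $\mathcal N$. We can arrange that $\|u_j\|_{C^1}\leq\kappa_0$, with $\kappa_0$ so small that $\psi+u$ is an immersion transversal to $\mathcal N$ and satisfying~\eqref{adm} whenever $\|u\|_{C^1}\leq2\kappa_0$.

We solve $w(\partial_tu)^\perp=\HHH_F-\eps^{2m}\EEE$ for $\psi+u$. By~\eqref{symbol}, with respect to a fixed connection $D$ this system has the form
$$
\partial_tu=(-1)^ma^{IJ}(x,u,Du)\,D_ID_Ju+R'\,,\qquad |I|=|J|=m+1\,.
$$
Here the scalar coefficients $a^{IJ}$ form a uniformly posit definite matrix. The remainder $R'$ is a sum of terms $c(x,u,Du)*D^{j_1}u*\dots*D^{j_l}u$ with $l\geq0$, $2\leq j_i\leq2m+1$ and $\sum(j_i-1)\leq2m+1$. A smooth solution exists for a short time by the standard theory of quasilinear parabolic systems~\cite{eid}.

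{\em Control in $C^1$.} As long as $\|u\|_{C^1}\leq2\kappa_0$, we have $|D^2u|\leq C(1+|\AAA|)$ and $|\partial_tu|\leq C|(\partial_tu)^\perp|$. The energy identity and~\eqref{hamilton} then give
$$
\|u(t)\|_{W^{2,2m}}\leq C\,,\qquad \|u(t)-u_j\|_{L^2}\leq C\sqrt t\,,
$$
uniformly in $j$. Since $W^{2,2m}$ embeds compactly in $C^1$, there is $\tau>0$ independent of $j$ such that $\|u(t)\|_{C^1}\leq3\kappa_0/2$ for $t\leq\tau$, as long as the solution exists.

{\em Higher derivatives.} Fix $s\geq2$ and let $k=s+m+1$. Differentiating the equation and integrating by parts, we obtain
$$
\frac{d}{dt}\int|D^su|^2\leq-c\int|D^ku|^2+C\sum\int|D^{j_1}u|\cdots|D^{j_l}u|\,.
$$
In each product we have $2\leq j_i\leq k$ and $\sum(j_i-1)\leq2(k-1)$, and at most one $j_i$ equals $k$.

By compactness in $C^1$, we can write $u=u'+u''$, where $u'$ is a mollification with uniformly bounded derivatives and $\|u''\|_{C^1}$ is as small as we like. The Gagliardo--Nirenberg inequality between $C^1$ and $H^k$, applied to $u''$, gives for every $\kappa>0$
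$$
\int|D^ju|^{\frac{2(k-1)}{j-1}}\leq\kappa\|u\|_{H^k}^2+C_\kappa\,,\qquad2\leq j<k\,.
$$
By Young's inequality all the products can be absorbed, and $\frac{d}{dt}\int|D^su|^2\leq C_s$. So the solution extends smoothly to $[0,\tau]$. A time--dependent reparametrization, which carries $w$ along, makes the velocity normal.
\end{proof}

We now apply Proposition~\ref{step} repeatedly, stopping to halve the parameter when required. A halving lowers the energy by $(1-4^{-m})\delta\geq\delta/2$, and the energy decreases between halvings. Hence only finitely many values of the parameter occur, and the restarting times cannot accumulate. We have proved the following theorem.

\begin{teo}\label{exist}
For every smooth immersion $\varphi_0$ and all $\eps,\delta\in(0,1]$ with $\eps^{2m}\cB(\varphi_0)<\delta$, there is a controlled flow defined for all $t\geq0$. In any such flow the parameter is halved at most $2\cE_\eps(\varphi_0)/\delta$ times. The flow with $w\equiv1$ and constant $\eps$ also exists and is smooth for all $t\geq0$.
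\end{teo}

\section{A Priori Estimates}

By Proposition~\ref{balance}, the effect of the bending term is measured by $\cQ$, which contains derivatives of order much higher than those controlled by the energy. To estimate it, we first show that the flatness radius is rarely small. The following lemma is a variant of the Hardy inequality for exponents larger than the dimension~\cite{lewis}.

\begin{lemma}\label{hardy}
For $a>n$ and small $\theta>0$, every immersion satisfies
$$
\int_M r_\theta^{-a}\,d\mu\leq C(n,N,a,\theta)\int_M|\AAA|^a\,d\mu\,.
$$
\end{lemma}

\begin{proof}
For a plane $\pi$, let $U=\{|P-\pi|<\theta/2\}$ and $U'=\{|P-\pi|<\theta/4\}$. A bounded number of sets $U'$ cover $M$, so it suffices to estimate the integral on one of them. On $U$ the map $\pi\varphi$ is a local diffeomorphism into $\pi\simeq\R^n$, and it is almost an isometry.

For $p\in U'$, let $R(p)$ be the radius of the largest open disc centered at $\pi\varphi(p)$ which lifts to $U$ through $p$, and let $D_p$ be the lifted disc. A curve from $p$ of length less than $R(p)$ stays in $D_p$. Hence $r_\theta(p)\geq R(p)$.

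By maximality, $\sup_{D_p}|P-\pi|=\theta/2$, since otherwise the lift would extend beyond the closed disc. So $P$ oscillates by at least $\theta/4$ on $D_p$. Fix $q\in(n,a)$. Morrey's inequality on the disc gives $\int_{D_p}|\AAA|^q\,d\mu\geq cR(p)^{n-q}$. For small $c_1$, the set where $|\AAA|\leq c_1/R(p)$ contributes at most half of this bound. Therefore
$$
R(p)^{-a}\leq CR(p)^{q-n-a}\int_{D_p\cap\{|\AAA|>c_1/R(p)\}}|\AAA|^q\,d\mu\,.
$$

Given $x$, the map $\pi\varphi$ is injective on $\{p\in U':x\in D_p\}$. Indeed, such a point $p$ is the endpoint of the unique lift, starting at $x$, of the segment from $\pi\varphi(x)$ to $\pi\varphi(p)$. On this set we also have $R(p)>|\pi\varphi(p)-\pi\varphi(x)|$. By Fubini's theorem,
$$
\int_{U'}R^{-a}\,d\mu\leq C\int_M|\AAA(x)|^q\int_{\R^n}\max\Big\{|y|,\frac{c_1}{|\AAA(x)|}\Big\}^{q-n-a}dy\,d\mu(x)
\leq C\int_M|\AAA|^a\,d\mu\,.\qedhere
$$
\end{proof}

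\begin{lemma}\label{elliptic}
There is $\eta=\eta(n,N,m)>0$ with the following property. If $\ell$ is $K$--Lipschitz and $0<\ell\leq\min\{1,Kr_\eta\}$, then for every real $a$
$$
\int_M\ell^a\qol^2\,d\mu\leq C\int_M\ell^{a+2}|\EEE|^2\,d\mu+C\int_M\ell^{a+2-4m}|\AAA|^2\,d\mu\,,\qquad C=C(n,N,m,K,a)\,.
$$
\end{lemma}

\begin{proof}
Consider first a graph $u$ over $\BB_2\subset\R^n$ with $|Du|\leq2\eta$. Subtracting an affine function, we obtain $\tilde u$ with $|D\tilde u|\leq4\eta$ and $\|\tilde u\|_{L^2(\BB_2)}\leq C\|\AAA\|_{L^2(\BB_2)}$. On balls of radius between $1$ and $2$, the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{moser}
\big\||D^{j_1}u|\cdots|D^{j_l}u|\big\|_{L^2}\leq C\|D\tilde u\|_{L^\infty}^{l-1}\|\tilde u\|_{H^{k+1}}\,,
\qquad j_i\geq2\,,\quad\textstyle\sum(j_i-1)=k\,.
\end{equation}
Let $\Lambda(s)=\|\tilde u\|_{H^{2m+2}(\BB_s)}$. Then the remainder in~\eqref{graph} satisfies $\|R\|_{L^2(\BB_s)}\leq C\eta\Lambda(s)$. The interior estimate for $\Delta^{m+1}$ gives, for $1\leq s<s'\leq2$,
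$$
\Lambda(s)\leq C\eta\,\Lambda(s')+C\|\EEE\|_{L^2(\BB_2)}+C(s'-s)^{-2m-2}\|\AAA\|_{L^2(\BB_2)}\,.
$$
We fix $\eta$ so that $C\eta\leq1/2$. The usual iteration lemma then removes the first term on the right. Using~\eqref{moser} again, we find for $1\leq k\leq2m$
$$
\|\qol^k\|_{L^2(\BB_1)}\leq C\|\EEE\|_{L^2(\BB_2)}+C\|\AAA\|_{L^2(\BB_2)}\,.
$$

We apply this at each $p\in M$, at the scale $s=s(p)=\ell(p)/(16K)$. Since $s^{4m}\leq s^{2k}$, we get
$$
\int_{B_s(p)}\qol^2\,d\mu\leq C\int_{B_{3s}(p)}\big(s^2|\EEE|^2+s^{2-4m}|\AAA|^2\big)\,d\mu\,.
$$
Finally, we multiply by $s(p)^{a-n}$ and integrate in $p$. The function $s$ is $\frac1{16}$--Lipschitz. Hence $p\in B_{s(x)/2}(x)$ implies $x\in B_{s(p)}(p)$, and $x\in B_{3s(p)}(p)$ implies $p\in B_{4s(x)}(x)$. These two balls around $x$ have measure comparable to $s(x)^n$, and on them $s$ is comparable to $s(x)$. Fubini's theorem gives the claim.
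\end{proof}

\begin{prop}\label{small}
Consider a flow with initial energy at most $E_0$, and let $C$ depend on $n,N,m,F,K,E_0$.
\begin{enumerate}
\item A controlled flow with parameters $(\eps,\delta)$ satisfies
$$
\int_M(w-1)\,d\mu\leq C\delta\,,\qquad \cQ\leq C\eps^2\cD+C\delta^{1/m}\,.
$$
\item A flow with $w\equiv1$ and constant $\eps$ satisfies
$$
\cQ\leq C\eps^2\cD+C\big(\mathcal Z^{1/(2m)}+\mathcal Z\big)\,,\qquad\text{where}\quad\mathcal Z=\int_M|\eps\AAA|^{4m}\,d\mu\,.
$$
\end{enumerate}
\end{prop}

\begin{proof}
We write $\eps$ for the current parameter, which is at most the initial one. In both cases $\mu(M)\leq C$, and equation~\eqref{flow} gives $\eps^{2m}|\EEE|\leq w|X|+C|\AAA|$.

(1) Where $w>1$ we have $\ell\geq r_{\eta/2}$. So the first estimate follows from Lemma~\ref{hardy}, inequality~\eqref{hamilton} and the bound $\eps^{2m}\cB\leq\delta$. Lemma~\ref{elliptic} with $a=2m$ gives
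$$
\cQ=\eps^{2m}\int\ell^{2m}\qol^2\leq C\int\frac{\ell^2}{w}|\eps^{2m}\EEE|^2+C\int w\ell^2|\AAA|^2
\leq C\eps^2\cD+C\int w^{1-1/m}|\eps\AAA|^2\,.
$$
By H\"older's inequality and~\eqref{hamilton}, the last integral is at most $C\delta^{1/m}$.

(2) Lemma~\ref{elliptic} with $a=0$ and $\ell=\min\{\eps,r_\eta\}$ gives
$$
\cQ\leq C\eps^2\cD+C\int(\eps/\ell)^{4m-2}|\eps\AAA|^2\,.
$$
By Lemma~\ref{hardy}, $\int(\eps/\ell)^{4m}\leq C+C\mathcal Z$. We conclude again by H\"older's inequality.
\end{proof}

\section{A Michael--Simon Inequality with Stress}

In this section $\mu$ denotes the weight of an integral $n$--varifold $\VV$ in $\R^N$. We assume that
\begin{equation}\label{fS}
\delta_F\VV(Y)=\int Y\cdot df+\int DY:dS
\end{equation}
for all test fields $Y$, where $f$ and $S$ are finite measures. We write $\|\cdot\|$ for the total variation.

\begin{teo}\label{MS}
If $\mu$, $f$ and $S$ have compact support, then
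$$
\|\mu\|\leq C\|\mu\|^{1/n}\|f\|+C\|S\|\,,\qquad C=C(n,N,F)\,.
$$
\end{teo}

\begin{proof}
By scaling we may assume $\|\mu\|=1$. We suppose that $\|f\|+\|S\|\leq1/\Lambda$ and reach a contradiction for large $\Lambda$. The idea is that under the heat flow all the mass passes from high to low $n$--density, while the rank condition makes this passage too slow. We use a second large constant $L$, chosen before $\Lambda$. The constants $C$ depend on neither.

\smallskip
{\em Step 1: the heat flow.} Let $G_t$ be the heat kernel of $\R^N$ and let $\gamma=(N-n)/2$. Define
$$
\rho=G_t*(\mu+|S|)\,,\qquad v=\nabla\log\rho\,,\qquad
Z=\frac{G_t*(\Sigma_F\mu-S)}{\rho}\,,\qquad h=\frac{G_t*f}{\rho}\,,
$$
where in this proof $\nabla$ is the Euclidean gradient and $*$ is convolution. Then $|Z|\leq C$, and~\eqref{fS} becomes
\begin{equation}\label{Zv}
Zv=-\dive Z-h\,.
\end{equation}
From $(\partial_t-\Delta)(\rho|Z|^2)=-2\rho|\nabla Z|^2$ we obtain
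\begin{equation}\label{square}
\int_0^\infty\!\!\int\rho|\nabla Z|^2\,dx\,dt\leq C\,.
\end{equation}
Direct differentiation shows that $\nabla v+I/(2t)$ is a positive multiple of a covariance matrix. This gives the Li--Yau--Hamilton inequality
\begin{equation}\label{LYH}
\nabla v\geq-\frac{I}{2t}\,.
\end{equation}
Finally, let $\tilde\rho=G_{2t}*(\mu+|S|)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{grad}
\rho|v|+\rho|\nabla Z|\leq C|\nabla G_t|*(\mu+|S|)\leq Ct^{-1/2}(\rho\tilde\rho)^{1/2}\,.
\end{equation}

\smallskip
{\em Step 2: cutting out the regions of high density.} Let $\lambda=\mu+\Lambda(|f|+|S|)$, which has mass at most $2$, and let $\omega_n$ be the volume of the unit $n$--ball. Set
$$
s(x)=\max\{s\geq0\,:\,\lambda(\overline\BB_s(x))\geq\omega_ns^n/2\}\,.
$$
Then $s\leq C$, and $s>0$ at $\mu$--almost every point. Vitali's lemma gives disjoint balls $\overline\BB_{s_i}(x_i)$, with $s_i=s(x_i)>0$, such that every $x$ with $s(x)>0$ satisfies $s(x)\leq2s_i$ and $|x-x_i|\leq3s_i$ for some $i$. In particular $\sum s_i^n\leq C$.

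Choose functions $\chi_i(x,t)\in[0,1]$ which vanish on $\BB_{4s_i}(x_i)\times[0,4s_i^2]$, equal one outside $\BB_{5s_i}(x_i)\times[0,5s_i^2]$, and satisfy $s_i|\nabla\chi_i|+s_i^2|\partial_t\chi_i|\leq C$. Let $\chi=\inf_i\chi_i$. For $t$ bounded away from zero only finitely many indices matter, so $\chi$ is Lipschitz there.

If $\chi(x,t)>0$, then $s(x)<\sqrt t$, and hence $t^\gamma G_t*\lambda(x)\leq C$. Let $u=\log(t^\gamma\rho)$. On the set $\mathcal A=\{\chi>0,\ u\geq-2L\}$ it follows that
\begin{equation}\label{good}
|h|+\operatorname{dist}(Z,\mathcal C)\leq Ce^{2L}/\Lambda\,,
\end{equation}
where $\mathcal C$ is the convex hull of the matrices $\Sigma_F(P)$.

\smallskip
{\em Step 3: directions in which $v$ is controlled.} Every $Z_0\in\mathcal C$ has rank at least $n$, so $Z_0^T$ is injective on some $n$--plane $W$. For $Z$ near $Z_0$, the orthogonal projection $Q(Z)$ onto $Z^TW$ has rank $n$ and is smooth in $Z$. It satisfies $|Q(Z)y|\leq C|Zy|$ for all $y$.

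Cover the compact set $\mathcal C$ by finitely many such neighborhoods, with projections $Q_a$. Take a subordinate smooth partition of unity $\zeta_a$ on a neighborhood of $\mathcal C$, and put $\overline Q=\sum_a\zeta_aQ_a$. We evaluate these functions at $Z(x,t)$. By~\eqref{Zv} and~\eqref{good}, for large $\Lambda$ we have on $\mathcal A$
\begin{equation}\label{Q}
0\leq\overline Q\leq I\,,\qquad\tr(I-\overline Q)=2\gamma\,,\qquad
|Q_av|\leq C(|\nabla Z|+|h|)\ \text{ where }Z\in\operatorname{spt}\zeta_a\,.
\end{equation}

\smallskip
{\em Step 4: the mass at low density.} Let $\Psi$ be smooth and nonincreasing, with $\Psi=1$ on $(-\infty,-2L]$, $\Psi=0$ on $[-L,\infty)$ and $|\Psi'|+|\Psi''|\leq C/L$. Put
$$
\Phi=\rho\Psi(u)\,,\qquad g=-\rho\Psi'(u)\,,\qquad\Gamma=-\int_0^\rho\Psi'(\log(t^\gamma z))\,dz\,.
$$
Then $0\leq g,\Gamma\leq C\rho/L$. At each time both functions vanish outside the compact set $\{u\geq-2L\}$. Moreover,
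$$
\nabla\Gamma=gv\,,\qquad\nabla g=-\rho(\Psi'+\Psi'')v\,,\qquad
(\partial_t-\Delta)\Phi=\nabla g\cdot v-\frac\gamma t\,g\,.
$$
Hence
\begin{equation}\label{dPhi}
\frac{d}{dt}\int\chi\Phi=\int\big(\Phi\,\partial_t\chi-\nabla\chi\cdot\nabla\Phi\big)+J\,,\qquad
J=\int\chi\Big(\nabla g\cdot v-\frac\gamma t\,g\Big)\,.
\end{equation}
We claim that
\begin{equation}\label{J}
J\leq\frac CL\int_{\mathcal A}\rho\big(|\nabla Z|^2+|h|^2\big)+\frac CL\int\rho\,|\nabla\chi|\big(|v|+|\nabla Z|\big)\,,
\end{equation}
where the integrals are taken in space at the time $t$.

Split $v=\overline Qv+(I-\overline Q)v$ and integrate the second part by parts. By~\eqref{LYH} and~\eqref{Q}, $-\tr((I-\overline Q)\nabla v)\leq\gamma/t$. Therefore
$$
J\leq\int\chi\,\nabla g\cdot\overline Qv+\int g|\nabla\chi||v|+\int\chi g\,\dive\overline Q\cdot v\,.
$$
The first two integrals obey~\eqref{J}, because $v\cdot\overline Qv=\sum\zeta_a|Q_av|^2$. In the third one we write
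$$
\dive\overline Q\cdot v=\sum_a(\nabla\zeta_a+\zeta_a\dive Q_a)\cdot Q_av+\sum_a\zeta_a\dive Q_a\cdot Q_a^\perp v\,.
$$
The first sum is controlled by~\eqref{Q}. For the second, fix $a$ and write $Q=Q_a$ and $\xi=\chi\zeta_a$. We integrate by parts, and the second derivatives of $Q$ cancel:
\begin{align*}
\int\xi g\,\dive Q\cdot Q^\perp v&=\int\xi\,Q^\perp_{ij}\,\partial_i\Gamma\,\partial_lQ_{jl}\\
&=\int\xi\,Q^\perp_{ij}\,\partial_iQ_{jl}\,\partial_l\Gamma
+\int\Gamma\big[\partial_l(\xi Q^\perp_{ij})\,\partial_iQ_{jl}-\partial_i(\xi Q^\perp_{ij})\,\partial_lQ_{jl}\big]\,.
\end{align*}
The last integral obeys~\eqref{J}. Since $Q$ is a projection, $Q^\perp(\partial_iQ)=Q^\perp(\partial_iQ)Q$. So the first integral on the last line involves $\nabla\Gamma$ only through $Q\nabla\Gamma=gQv$, and it obeys~\eqref{J} by~\eqref{Q}. The claim is proved.

\smallskip
{\em Step 5: conclusion.} We have $\lambda(\overline\BB_s(x_i))\leq Cs^n$ for $s\geq s_i$, and $\Phi\leq e^{-L}t^{-\gamma}$ everywhere. Hence, for $t=s_i^2\tau$ with $\tau\leq5$,
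$$
\int_{\BB_{5s_i}(x_i)}(\rho+\tilde\rho)\leq Cs_i^n\,,\qquad
\int_{\BB_{5s_i}(x_i)}\Phi\leq Cs_i^n\min\{1,e^{-L}\tau^{-\gamma}\}\,.
$$
We use these bounds together with~\eqref{grad}, the identity $\nabla\Phi=\rho(\Psi+\Psi')v$ and the Cauchy--Schwarz inequality. The time integral of all the terms in~\eqref{dPhi} and~\eqref{J} which contain a derivative of $\chi$ is then at most $C\,o_L\sum s_i^n$, where
$$
o_L=\frac1L+\int_0^5\tau^{-1/2}\min\{1,e^{-L}\tau^{-\gamma}\}^{1/2}\,d\tau\longrightarrow0\qquad\text{as }L\to\infty\,.
$$

Since $\mu$--almost every point lies in some $\BB_{4s_i}(x_i)$, we have $\limsup_{t\to0}\int\chi\Phi\leq\|S\|$. On the other hand, $t^\gamma\rho\leq Ct^{-n/2}$. So at a time $t_L$ depending only on $L$, $n$ and $N$ we have $\chi=\Psi(u)=1$ everywhere, and $\int\chi\Phi=1+\|S\|$. Integrating~\eqref{dPhi} and using~\eqref{square} and~\eqref{good}, we arrive at
$$
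1\leq C\,o_L+C\,t_L\,e^{4L}/\Lambda^2\,.
$$
This is false if we choose first $L$ and then $\Lambda$ large enough.
\end{proof}

We deduce a closure theorem along classical lines. The last part of the proof is Allard's strong constancy argument~\cite{allard}, in the form used in~\cite{ddg,dp}.

\begin{teo}\label{closure}
Let $\VV_j$ be integral varifolds satisfying~\eqref{fS}, with $\sup_j(\|\mu_j\|+\|f_j\|)<\infty$ and $\|S_j\|\to0$. If $\VV_j\to\VV$, then $\VV$ is integral.
\end{teo}

\begin{proof}
We may assume that $|f_j|$ converges weakly to a measure $\sigma$. Clearly $\delta_F\VV$ is a finite measure. Let $\mu$ be the weight of $\VV$.

{\em Rectifiability.} Fix $x\in\operatorname{spt}\mu$, and let $y_j(s)=\mu_j(\BB_s(x))$ and $y(s)=\mu(\BB_s(x))$. For almost every $s$, a radial cutoff shows that the restriction of $\VV_j$ to $\BB_s(x)$ satisfies~\eqref{fS} with $\|S\|\leq\|S_j\|$ and
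$$
\|f\|\leq|f_j|(\BB_s(x))+C\frac{d}{ds}(\mu_j+|S_j|)(\BB_s(x))\,.
$$
We apply Theorem~\ref{MS}. For $s$ bounded away from zero and $j$ large, $y_j(s)$ is bounded below, so the term $C\|S_j\|$ can be absorbed. We divide by $y_j^{1/n}$, integrate over an interval of radii, let $j\to\infty$ and differentiate. This gives
$$
y(s)^{1-1/n}\leq C\sigma(\overline\BB_s(x))+Cy'(s)\qquad\text{for almost every }s>0\,.
$$
For $\mu$--almost every $x$ we have $\sigma(\overline\BB_s(x))\leq C_x\,y(s)$ for almost all small $s$. If $x$ is not an atom of $\mu$, it follows that $(y^{1/n})'\geq c$ for almost all small $s$, and so $y(s)\geq(cs)^n$. At an atom the density is infinite. By Theorem~\ref{rect}, $\VV$ is rectifiable.

{\em Integrality.} At $\mu$--almost every point, $\VV$ has a tangent plane $\pi$ with a multiplicity $\vartheta\in(0,\infty)$, and $\sigma(\overline\BB_s)\leq Cs^n$. We blow up there along a diagonal sequence. Thus we may assume that $\VV_j$ converges to $\vartheta$ times the plane $\pi$, with $|f_j|$ locally bounded and $\|S_j\|\to0$.

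Let $\zeta(x)=\zeta_1(\pi x)\zeta_2(\pi^\perp x)$, where $\zeta_1$ and $\zeta_2$ are cutoffs supported in the unit balls and equal to one near the origin. For $z\in\pi$, let $N_j(z)$ count with multiplicity the points of $\VV_j$ with $\pi x=z$ and $|\pi^\perp x|<1$. Put $u_j=\zeta_1N_j$. By the area formula and varifold convergence, $u_j\,dz-\pi_\#(\zeta\mu_j)\to0$ in total variation.

We test~\eqref{fS} with $\zeta(x)Y(\pi x)$, where $Y:\pi\to\pi$. Since $\Sigma_F(\pi):D(Y\circ\pi)=F(\pi)\dive Y$ and $\int\zeta\,|\Sigma_F(P)-\Sigma_F(\pi)|\,d\VV_j\to0$, we obtain on $\pi$
$$
Du_j=\dive X_j+b_j\,,\qquad\|X_j\|\to0\,,\qquad\|b_j\|\leq C\,,
$$
for measures $X_j$ and $b_j$ supported in a fixed ball. Hence
$$
u_j=\Delta^{-1}\dive\dive X_j+\Delta^{-1}\dive b_j\,.
$$
The second term is precompact in $L^1_{\rm loc}$. The first term is therefore a locally integrable function. It tends to zero in distributions, and also in measure, by the weak $L^1$ Calder\'on--Zygmund estimate applied to mollifications of $X_j$. So a subsequence of $u_j$ converges in measure to its distributional limit, which is $\vartheta\zeta_1$. As $N_j$ takes integer values, $\vartheta$ is an integer.
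\end{proof}

\section{Convergence}

Fix a smooth immersion $\varphi_0:M\to\R^N$. We mark with an index $j$ the objects associated with a sequence of flows $\varphi^j$ starting from $\varphi_0$. These will be either controlled flows or flows without controls, and in both cases the initial parameters $\eps_j$ tend to zero. The energies are nonincreasing, so for some $E_0$
\begin{equation}\label{energy}
\sup_t\|e^j_t\|\leq E_0\,,\qquad\int_0^\infty\cD_j\,dt\leq E_0\,.
\end{equation}

\begin{prop}\label{limit}
Suppose that $\sup_t\int_M(w_j-1)\,d\mu^j_t\to0$ and that $\int_0^T\cQ_j\,dt\to0$ for every $T$. Then the following hold along a subsequence.
\begin{enumerate}
\item For every $t\geq0$ the measures $e^j_t$ converge to $e_t$, where $(e_t)$ is an integral $F$--Brakke flow and $e_0=(\varphi_0)_\#(F\mu)$.
\item For almost every $t$, the bending energy tends to zero and $\VV^j_t\to\VV_t$ as varifolds.
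\item If $M$ is oriented, for every $t$ the cycles $(\varphi^j_t)_\#[M]$ converge to an integral cycle $\mathbf C_t$. Its mass measure is at most $Ce_t$, and for every test form $\alpha$
$$
|\mathbf C_t(\alpha)-\mathbf C_s(\alpha)|\leq C|t-s|^{1/2}\sup|d\alpha|\,.
$$
\end{enumerate}
\end{prop}

The last assertion limits the sudden loss of mass which Brakke's inequality alone would allow.

\begin{proof}
{\em The measures.} At a halving, $e_t^j$ jumps downwards as a measure. By~\eqref{local}, for every nonnegative $\phi\in C_c^\infty(\R^N)$ the function
$$
t\mapsto e^j_t(\phi)-C_\phi\int_0^t\big(\sqrt{\cD_j}+\sqrt{\cQ_j\cD_j}\big)
$$
is nonincreasing. Thus $e^j_t(\phi)$ has uniformly bounded variation on bounded intervals. Helly's theorem and a diagonal argument give $e^j_t\to e_t$ for every $t$. The value of $e_0$ follows from $\eps_j\to0$.

{\em The varifolds.} We may assume that $\cQ_j(t)\to0$ for almost every $t$. By~\eqref{stress}, at such times both $\|S^j_t\|$ and the bending energy tend to zero. By Fatou's lemma, we also have $\liminf_j\cD_j(t)<\infty$ for almost every $t$.

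Fix such a time, and consider any subsequence along which $\cD_j(t)$ is bounded. Then $\int w_j|X^j|\,d\mu^j_t$ is bounded. By~\eqref{momentum} and Theorem~\ref{closure}, every varifold limit of this subsequence is integral, and its $F$--energy measure is $e_t$. This determines its tangent planes, hence also its multiplicity. So the limit does not depend on the subsequence, and we call it $\VV_t$.

On the set $\{\liminf_j\cD_j<\Lambda\}$, the varifold $\VV_t$ is the limit along the indices with $\cD_j(t)<\Lambda$, so it is measurable in $t$. Moreover, $|\{\cD_j\geq\Lambda\}|\leq E_0/\Lambda$. It follows that $\VV^j_t\to\VV_t$ in measure on bounded time intervals. Passing to a further subsequence, we obtain~(2).

{\em The velocity.} Push the vector measures $X^j\,d\mu^j_t\,dt$ forward by the maps $(\varphi^j,P^j,t)$. By~\eqref{energy}, along a subsequence they converge to $X\,d\VV_t\,dt$ for some $X\in L^2(d\VV_t\,dt)$. For nonnegative test functions $\phi$ we have
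$$
\int_{t_1}^{t_2}\!\!\int\phi|X|^2\,d\VV_t\,dt\leq\liminf_j\int_{t_1}^{t_2}\!\!\int_M\phi\,w_j|X^j|^2\,d\mu^j_t\,dt\,.
$$
Since $\VV_t$ is rectifiable, $X$ is a function of $(x,t)$ alone. The extra friction disappears in the limit, because
$$
\int_0^T\!\!\int_M(w_j-1)|X^j|\,d\mu^j_t\,dt\leq E_0^{1/2}\Big(\int_0^T\!\!\int_M(w_j-1)\,d\mu^j_t\,dt\Big)^{1/2}\to0\,.
$$
We multiply~\eqref{momentum} by a test function of time, integrate and pass to the limit. This shows that $X=\HHH_F$ for almost every $t$.

{\em Brakke's inequality.} Integrate~\eqref{local} over $[t_1,t_2]$, with $\phi\geq0$. The jumps at the halvings have the favorable sign, and $\int_{t_1}^{t_2}\sqrt{\cQ_j\cD_j}\,dt\to0$. The term with $\partial_t\phi$ converges by dominated convergence. The flux term converges because it is linear in $X^j$, with a coefficient continuous in $(x,P,t)$, and because by~\eqref{energy} no mass concentrates at $t_1$ or $t_2$. Together with the lower semicontinuity above, this gives~\eqref{brakke}.

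{\em The cycles.} By the homotopy formula, the integral of $\alpha$ over $\varphi^j$ changes between the times $s$ and $t$ by at most
$$
C\sup|d\alpha|\int_s^t\!\!\int_M|X^j|\,d\mu^j\,dt'\leq C|t-s|^{1/2}\sup|d\alpha|\,.
$$
Assertion~(3) follows from the Arzel\`a--Ascoli theorem and the Federer--Fleming closure theorem.
\end{proof}

Proposition~\ref{small} and the bound~\eqref{energy} verify the hypotheses of Proposition~\ref{limit} in the two situations below. We have thus proved our main results.

\begin{teo}\label{main}
Let $2m>n$, let $F$ satisfy the atomic condition, and let $\varphi_0:M\to\R^N$ be any smooth immersion of a closed $n$--manifold. Let $\varphi^j$ be any controlled flows starting from $\varphi_0$, with parameters $(\eps_j,\delta_j)\to(0,0)$. Then a subsequence converges for all times, in the sense of Proposition~\ref{limit}, to an integral $F$--Brakke flow starting from $\varphi_0$.
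\end{teo}

\begin{teo}\label{pure}
The same conclusion holds for the $L^2$--gradient flows of $\cE_{\eps_j}$ without controls, where $\eps_j\to0$, provided that
\begin{equation}\label{criterion}
\int_0^T\!\!\int_M|\eps_j\AAA|^{4m}\,d\mu^j_t\,dt\to0\qquad\text{for every }T>0\,.
\end{equation}
\end{teo}

Finally, we identify the limit for hypersurfaces. Let $F=1$ and $N=n+1$, and let $\varphi_0$ embed $M$ as the oriented boundary of a bounded open set $\Omega$. Let $U(x,t)$ be a level set solution of the mean curvature flow~\cite{cgg,es} whose initial datum is positive in $\Omega$, negative outside $\overline\Omega$, and constant near infinity. Let $\chi^j_t$ be the winding number function of the immersion $\varphi^j_t$.

\begin{cor}\label{levelset}
Under the hypotheses of Theorem~\ref{main} or Theorem~\ref{pure}, at every time $t$ at which $\{U(\cdot,t)=0\}$ has zero Lebesgue measure, the whole sequence $\chi^j_t$ converges in $L^1_{\rm loc}$ to the characteristic function of $\{U(\cdot,t)>0\}$.
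\end{cor}

\begin{proof}
The space--time gradient of $\chi^j$ is bounded by the image of $(1+|X^j|)\,d\mu^j_t\,dt$. The functions $\chi^j_t$ are bounded in $BV$ on bounded time intervals, and $\|\chi^j_t-\chi^j_s\|_{L^1}\leq C|t-s|^{1/2}$. So any subsequence has a further subsequence along which Proposition~\ref{limit} applies and $\chi^j_t\to\chi_t$ in $L^1_{\rm loc}$ for all $t$. The limit $\chi$ is continuous in time with values in $L^1$, and it is locally constant away from the space--time support of the Brakke flow. By Ilmanen's inclusion theorem~\cite[Sec.~10]{ilm}, this support lies in $\{U=0\}$.

Every component $O$ of $\{U\neq0\}$ meets $\{t=0\}$. Otherwise the function equal to $|U|$ on $O$ and to zero elsewhere would be a nonzero viscosity subsolution with zero initial datum, against the comparison principle. Hence $\chi=1$ on $\{U>0\}$ and $\chi=0$ on $\{U<0\}$. At the times in the statement, the limit is therefore independent of the subsequence.
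\end{proof}

\section{Some Remarks and Open Problems}

\subsection{Removing the Controls}
The main open question is whether~\eqref{criterion} always holds. Heuristically, a neck pinch leaves a tube with curvature of order $1/\eps$ and area $O(\eps)$, which satisfies~\eqref{criterion} with room to spare. Such a tube would trigger neither control if $K$ is large and $\delta\gg\eps$. What we cannot exclude is that thin parts multiply, or that they are compressed far below the scale $\eps$. Deciding this seems to require information on the complete critical points of $\cE_1$ and on their stability.

\subsection{Other Functionals}
We used only three properties of the smoothing term: its polynomial structure, inequality~\eqref{hamilton}, and the leading part~\eqref{graph}. We expect the proof to apply also to the functionals built from the squared distance function in~\cite{dg,em}, but we have not checked the details.

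\subsection{The Limit Flow}
When the level set flow fattens, we do not know which Brakke flow is selected, nor whether it depends on the subsequence. Moreover, varifold convergence does not see the thin parts. In particular, it does not answer the question in~\cite{bmn} of whether the remnant of a convex hypersurface stays near the extinction point.

\end{document}
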